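\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsthm,enumitem,geometry,hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}

\newcommand{\OPT}{\mathtt{OPT}}
\newcommand{\R}{\mathbb R}
\newcommand{\eps}{\varepsilon}
\newcommand{\ang}[1]{\langle #1\rangle}
\newcommand{\FAS}{$\mathsf{FAS}$}
\newcommand{\FVS}{$\mathsf{FVS}$}
\DeclareMathOperator{\opt}{opt}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\tr}{tr}

\title{Approximating Directed Feedback Sets within $O(\log n\log\log n)$\\ in Almost Linear Time}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We give a randomized $O(\log n\log\log n)$-approximation algorithm for minimum-cost feedback arc set and feedback vertex set that runs in $m^{1+o(1)}$ time on a directed graph with $n$ vertices and $m$ arcs. This ratio has been attainable since the 1990s (Seymour~'95, Even et al.~'98), by rounding a linear program whose separation problem is the directed girth problem. Recursive balanced cuts are faster, but guarantee only $O(\log^{3/2}n)$. More generally, we obtain an $O(\log k\log\log k)$-approximation in almost linear time for directed multicut with $k$ symmetric demand pairs, and for the subset feedback problems.

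Our algorithm never solves the linear program. It runs the Multiplicative Weights Update (MWU) method on \emph{witnesses}, which are circulations that are expensive for every feasible solution to cut. Guided by a spectral embedding of the terminals, a short sequence of minimum-cost flows either produces a witness or shows that region growing makes progress.
\end{abstract}

\tableofcontents

\section{Introduction}

The Feedback Arc Set problem (\FAS) is a basic question about directed graphs. Given $G=(V,E)$ with costs $c\in\R^E_{\ge0}$, it asks for a cheapest set of arcs whose removal leaves no directed cycle. Equivalently, it asks for a ranking of the vertices that minimizes the cost of the backward arcs. In the Feedback Vertex Set problem (\FVS), vertices are removed instead. Both problems are on Karp's list of $\mathsf{NP}$-complete problems \cite{Kar72}.

Leighton and Rao \cite{LR99} obtained an $O(\log^2 n)$-approximation by recursively removing balanced directed cuts. Seymour \cite{Sey95} then bounded the integrality gap of the \emph{Cycle Covering LP}
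\begin{equation}\label{lp}
\min\Big\{\ang{c,\ell}\ :\ \sum_{e\in C}\ell_e\ge1\ \text{ for every directed cycle }C,\ \ \ell\ge0\Big\}.
\end{equation}
Even, Naor, Schieber and Sudan \cite{ENSS98} turned his argument into an $O(\log n\log\log n)$-approximation algorithm for both problems. To our knowledge, no better ratio has been published.

\paragraph{The Cost of Solving the LP.}
The bottleneck in this approach is \eqref{lp}. Testing whether $\ell$ is feasible amounts to computing the girth of a weighted directed graph. Under the $k$-Cycle Hypothesis, the girth cannot be approximated within $2-\delta$ in truly subquadratic time \cite{DV20}. The standard MWU solvers \cite{PST95,GK07,Fle00} find short cycles one at a time, and their running time bounds are at least quadratic on sparse graphs.

\paragraph{Fast Algorithms via Balanced Cuts.}
Directed cuts can be approximated much faster. Lau, Tung and Wang \cite{LTW24} approximate directed edge expansion within $O(\sqrt{\log n})$ in almost linear time. However, the recursion of Leighton and Rao has depth $\log n$. Even with $O(\sqrt{\log n})$-approximate balanced cuts, it guarantees only $O(\log^{3/2}n)$.

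We show that the better ratio and the faster running time can be had together.

\begin{theorem}[Main]\label{thm:main}
Let $G$ be a directed graph with $n$ vertices, $m\ge n-1$ arcs, and nonnegative costs. There is a randomized algorithm that, with high probability, computes an $O(\log n\log\log n)$-approximate solution to \FAS{} or \FVS{} in $m^{1+o(1)}$ time.
\end{theorem}

We prove this for a more general problem. In \emph{Symmetric Multicut}, the input also contains $k$ pairs of distinct vertices. A \emph{multicut} is a set $X\subseteq E$ such that no pair lies in one strong component of $G-X$, and we seek a cheapest multicut. Klein, Plotkin, Rao and Tardos \cite{KPRT97} gave an $O(\log^2k)$-approximation. Even, Naor, Rao and Schieber \cite{ENRS00} improved it to $O(\log k\log\log k)$, again by solving an LP.

\begin{theorem}\label{thm:multicut}
There is a randomized algorithm that, with high probability, computes an $O(\log k\log\log k)$-approximate solution to Symmetric Multicut in $(n+m+k)^{1+o(1)}$ time. The same holds for the subset versions of \FAS{} and \FVS, in which only the cycles through $k$ given arcs or vertices must be destroyed.
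\end{theorem}

Our ratios are relative to the integral optimum. The running time is that of minimum-cost flow, multiplied by $m^{O(1/\sqrt{\log\log m})}$. We do not optimize constants.

\subsection{The Region Growing Framework}

Given lengths $\ell$, call $c_e\ell_e$ the \emph{volume} of the arc $e$. Region growing \cite{LR99,GVY96} repeatedly removes a ball whose boundary is cheap compared with its volume. Seymour's version charges a ball of volume $b$, in a graph of volume $U$, about $b\log(U/b)\log\log n$. These charges telescope when we recurse inside the balls.

The only use of the feasibility of $\ell$ is to guarantee that \emph{balls of constant radius miss a constant fraction of the graph}. So it suffices to handle lengths for which this fails. In that case we want to tell the MWU method which arcs to lengthen. Its usual input would be a packing of short cycles. To finish in few rounds, the packing must be large and have low congestion, and finding it looks like a multicommodity flow problem.

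\subsection{Our Approach}

\paragraph{Witnesses.}
For $F\in\R^E_{\ge0}$, let $\opt(F)$ be the cost of a cheapest multicut under the costs $F$. This function is superadditive. Hence the MWU method can use, in place of a cycle packing, any vector $F$ of low congestion with $\opt(F)=\Omega(\ang{\ell,F})$ and $\opt(F)$ not too small. We call such a vector a \emph{witness}.

Our witnesses are circulations. Every multicut contains all arcs that enter some set holding between a quarter and three quarters of the terminals. A circulation crosses this set equally in both directions. So it suffices to route, inside a short circulation, an undirected graph on the terminals that is heavy across all balanced cuts.

\paragraph{Two Kinds of Rewards.}
We build this graph by matrix MWU. In each round the terminals are embedded in Euclidean space, and we seek a circulation whose paths join distant points. We list $m^{O(\eps)}$ pairs of well-separated point sets and offer a reward for each path from one set of a pair to the other. A single minimum-cost flow computation finds the most profitable circulation. If the profit is large, we have made progress towards a witness. If it is small, the dual solution shows that points far apart in the embedding are far apart in the graph, which is what region growing needs.

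Gaussian projections give few pairs of sets that together contain every distant pair of points. However, they only justify a reward of $\eps$. Used alone, they would multiply the approximation ratio by $1/\eps$. We avoid this by distinguishing two kinds of terminals.
\begin{itemize}
\item Terminals in crowded parts of the embedding are covered by $m^{O(\eps)}$ small clusters. Pairs of clusters justify a reward of $1$, so here we apply Seymour's lemma with a constant radius.
\item Around any other terminal we can only grow a ball of radius $\Theta(\eps)$. But this ball contains an $O(m^{-\eps})$ fraction of the terminals, so the recursion makes a lot of progress.
\end{itemize}
The losses add up to $O(\log\log k+1/\eps^2)$ instead of multiplying, and we can take $\eps\approx(\log\log m)^{-1/2}$.

\subsection{Related Work}

No constant-factor approximation for \FAS{} exists under the Unique Games Conjecture \cite{GHM11}. A recent preprint \cite{Ope26} shows that approximating \FVS{} within any constant is $\mathsf{NP}$-hard. Directed low-diameter decompositions \cite{BFHL25,Li25} are closely related to Seymour's rounding and can be computed quickly, but they take the lengths as input. In undirected graphs, the multicut LP can be approximated within $2^{O(1/\eps)}$ in time $m^{1+\mathrm{poly}(\eps)}$ \cite{HHL24,ALLS26}.

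Several of our tools come from fast graph partitioning. Khandekar, Rao and Vazirani \cite{KRV09} introduced flows between the two ends of a random projection. Arora and Kale \cite{AK16} developed the matrix MWU framework and its sketching. Sherman \cite{She09} showed that $n^{\eps}$ flow computations buy better separation. We treat outlying vectors in the spirit of \cite{AK16,OV11}. Our vertex potentials play the role of the directed term in the semimetric of \cite{ACMM05}, and circulations certify directed expansion in \cite{LTW24}. Our contribution is to use such certificates as the steps of a global MWU method over lengths, with the two kinds of rewards above.

\subsection{Paper Organization}

Section~\ref{sec:prelim} fixes notation and states the standard tools. Section~\ref{sec:mwu} reduces Symmetric Multicut to finding a split or a witness, and Section~\ref{sec:main} solves that problem. Section~\ref{sec:feedback} derives the results on feedback sets. Appendix~\ref{sec:missing} proves the standard lemmas in the form we use.

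\section{Preliminaries}\label{sec:prelim}

\paragraph{Conventions.}
From now on, $m$ denotes $|V|+|E|+k$. We assume that $m$ exceeds a large constant and, by repeating pairs, that $k\ge16$. ``With high probability'' means with probability $1-m^{-C}$ for a large constant $C$. There are $m^{1+o(1)}$ random steps, and we condition on all of them succeeding. We describe vector computations in real arithmetic. The inequalities involving them have constant slack, so $m^{o(1)}$-bit precision suffices.

We write $F(X)=\sum_{e\in X}F_e$. The function $\opt(F)=\min\{F(X):X\text{ is a multicut}\}$ is monotone and homogeneous, and $\opt(F+F')\ge\opt(F)+\opt(F')$. Let $\OPT=\opt(c)$.

\paragraph{Costs.}
We may assume that the costs are integers in $[1,m^4]$ and that $\OPT\ge1$. Indeed, find by binary search the least $\lambda\ge0$ such that $\{e:c_e\le\lambda\}$ is a multicut. If $\lambda=0$, we are done. Otherwise $\lambda\le\OPT\le m\lambda$. Replace $c_e$ by $\min\{m^4,\lfloor mc_e/\lambda\rfloor+1\}$. The new optimum is at most $2m\OPT/\lambda\le2m^2$. So an $O(\log^2m)$-approximate solution uses no arc of new cost $m^4$, and its original cost is at most $\lambda/m$ times its new cost.

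\paragraph{Flows.}
Consider a network with $M$ arcs whose costs $\mathrm{cost}(f)$ and capacities $u_f$ become integers bounded by $m^{O(1)}$ after scaling. A minimum-cost circulation can be found in $M^{1+o(1)}\log^{O(1)}m$ time \cite{CKL22,BCK23}. Within the same time, a shortest path computation in the residual graph \cite{BNW22} gives optimal potentials $\phi$. If the minimum cost is $-p$, then LP duality says that
\begin{equation}\label{eq:dual}
\sum_f u_fz_f=p,\qquad\text{where }z_f=\max\{0,\ \phi(y)-\phi(x)-\mathrm{cost}(f)\}\text{ for }f=(x,y).
\end{equation}
Using dynamic trees \cite{ST83}, a flow can be decomposed into at most $M$ weighted paths and cycles, and the endpoints and weights of the paths can be listed, in $O(M\log M)$ time.

\paragraph{Region Growing.}
Part (a) of the next lemma is from \cite{LR99,GVY96}, and part (b) is from \cite{Sey95}. A \emph{ball} of radius $r$ around $v$ is the set of vertices at distance at most $r$ from $v$. We write $\delta^+(B)$ for the set of arcs leaving $B$.

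\begin{lemma}[Region Growing]\label{lem:grow}
Consider a directed graph with costs $c$ and positive lengths $\ell'$, a vertex $v$, and numbers $s,R>0$. Let $b(B)$ be $s$ plus the volume of the arcs with tail in $B$, and suppose that $b(B)\le M$ for all $B$. Then each of the following holds for some ball $B$ of radius at most $R$ around $v$:
\begin{enumerate}[label=(\alph*)]
\item $c(\delta^+(B))\le b(B)\ln(M/s)/R$;
\item $c(\delta^+(B))\le b(B)\ln(eM/b(B))\cdot\ln\ln(eM/s)/R$.
\end{enumerate}
Such a ball can be found in time nearly linear in the number of arcs with tail in $B$.
\end{lemma}

\paragraph{Matrix MWU.}
Let $T$ be a set with $2\le t=|T|\le2m$, and let $\Pi$ be the projection of $\R^T$ onto the complement of the all-ones vector. Let $A_1,\dots,A_N$ be symmetric matrices with $0\preceq A_i\preceq\omega\Pi$. Define
\[
Y_i=\frac{\Pi\exp(-\sum_{j<i}A_j/\omega)}{\tr\big(\Pi\exp(-\sum_{j<i}A_j/\omega)\big)},
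\qquad v_a=\sqrt t\,Y_i^{1/2}e_a\quad(a\in T).
\]
The next two lemmas are standard \cite{AK16}.

\begin{lemma}[Regret]\label{lem:regret}
Every unit vector $f$ with $\Pi f=f$ satisfies
$\sum_i f^\top A_if\ge\frac12\sum_i\ang{A_i,Y_i}-\omega\ln t$.
\end{lemma}

\begin{lemma}[Sketch]\label{lem:sketch}
Using $O(N\log m)$ products of $\sum_{j<i}A_j$ with a vector, we can compute vectors $\hat v_a\in\R^{O(\log m)}$ with $\sum_a\hat v_a=0$ and $\sum_a\|\hat v_a\|^2=t$. With high probability, for all $a,b\in T$,
\[\|\hat v_a\|^2\le2\|v_a\|^2\qquad\text{and}\qquad\|\hat v_a-\hat v_b\|^2\le2\|v_a-v_b\|^2.\]
\end{lemma}

\section{MWU Framework with Witnesses}\label{sec:mwu}

\subsection{Splits and Witnesses}

Each demand pair contributes two \emph{terminals}, located at its two vertices. Terminals of different pairs are distinct even if they share a location. For $Q\subseteq V$, let $E(Q)$ be the set of arcs inside $Q$. Let $T(Q)$ be the set of terminals whose pair has both vertices in $Q$, and let $t(Q)=|T(Q)|$.

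Fix positive lengths $\ell$ and a \emph{seed} $s>0$. The \emph{weight} and the \emph{potential} of $Q$ are
\[
U(Q)=s\,t(Q)+\sum_{e\in E(Q)}c_e\ell_e,\qquad \Phi(Q)=U(Q)\ln\frac{U(Q)\,t(Q)}{s},
\]
where $\Phi(Q)=0$ if $t(Q)=0$. Note that $\Phi(Q)\ge0$. The definitions below use absolute constants $\beta,C_0>0$ and a parameter $\kappa=m^{o(1)}$, all fixed in Section~\ref{sec:main}, and the constant $\gamma=1/4000$.

\begin{definition}
A \emph{split} of $Q$ is a set $X\subseteq E(Q)$ together with a partition $\{Q_i\}$ of $Q$ such that
\begin{enumerate}[label=(S\arabic*)]
\item every strong component of $G[Q]-X$ lies in one part;
\item $t(Q_i)\le(1-\gamma)t(Q)$ for all $i$;
\item $c(X)\le C_0\log\log k\cdot\big(\Phi(Q)-\sum_i\Phi(Q_i)\big)$.
\end{enumerate}
A \emph{witness} for $Q$ is a vector $F$ supported on $E(Q)$ with $0\le F\le\kappa c$ and
\[\opt(F)\ge\beta\big(\ang{\ell,F}+U(Q)\big).\]
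\end{definition}

\begin{theorem}[Split or Witness]\label{thm:sw}
Suppose that $t(Q)>0$ and $U(Q)\le7ks$, and that $ks$ and all lengths are powers of two between $m^{-O(1)}$ and $m^{O(1)}$. With high probability, we can compute a split of $Q$ or a witness for $Q$ in $(|Q|+|E(Q)|+t(Q))\,m^{o(1)}$ time.
\end{theorem}

We prove this in Section~\ref{sec:main}. Here we use it to approximate Symmetric Multicut.

\subsection{One Round}

Let $\tau\le m^{O(1)}$ be a target value that is a positive power of two. Set $s=\tau/k$ and $\kappa'=\kappa(\log_2(7m)+1)$.

\begin{lemma}\label{lem:round}
Suppose that the lengths are powers of two, $c_e\ell_e\ge\tau/m$ for all $e$, and $\ang{c,\ell}\le4\tau$. In $m^{1+o(1)}$ time, we can find either a multicut of cost $O(\tau\log k\log\log k)$, or a vector $F$ with $0\le F\le\kappa'c$ and $\opt(F)\ge\beta(\ang{\ell,F}+\tau)$.
\end{lemma}

\begin{proof}
We maintain a family of disjoint pending sets, initially $\{V\}$, and a counter, initially $0$. Sets with $t(Q)=0$ are discarded. While a pending set $Q$ exists, we apply Theorem~\ref{thm:sw} to it.
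\begin{itemize}
\item Given a split, we add $X$ to the solution and replace $Q$ by its parts.
\item Given a witness, we add $U(Q)$ to the counter. If the counter is at least $\tau$, we stop and return the sum of all witnesses found. Otherwise we double the lengths on $E(Q)$ and keep $Q$ pending.
\end{itemize}
Initially $U(V)\le6\tau$. Splits do not increase the total weight of the pending sets, and all doublings together add less than $\tau$. So the total weight stays below $7\tau=7ks$, and Theorem~\ref{thm:sw} applies.

\paragraph{Correctness.}
The volume of an arc stays in $[\tau/m,7\tau]$, so its length is doubled at most $\log_2(7m)$ times. Thus, if we stop early, the returned sum $F$ satisfies $F\le\kappa'c$. Superadditivity gives the bound on $\opt(F)$, because the lengths only increase and the counter has reached $\tau$.

Otherwise no set remains, and (S1) implies that the solution is a multicut. The initial potential is $O(\tau\log k)$. As a function of $U(Q)$, the potential has derivative at most $1+\ln(14k^2)$. So the doublings add $O(\tau\log k)$ in total. By (S3), the solution costs $O(\tau\log k\log\log k)$.

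\paragraph{Running Time.}
By (S2), the recursion has depth $O(\log k)$. A set with no arcs has no witness, and any other set is doubled $O(\log m)$ times. Sets at the same depth are disjoint, so the total time is $m^{1+o(1)}$.
\end{proof}

\subsection{The Outer Loop}

\begin{lemma}\label{lem:outer}
Theorem~\ref{thm:sw} implies Theorem~\ref{thm:multicut} for Symmetric Multicut.
\end{lemma}

\begin{proof}
Fix $\tau$, set $w_e=1$ for all $e\in E$, and perform $N'=\lceil\kappa'\ln m\rceil$ rounds. In each round, let $\ell_e$ be the least power of two with
\[c_e\ell_e\ge\tau\Big(\frac{w_e}{\|w\|_1}+\frac1m\Big).\]
Then $\ang{c,\ell}\le4\tau$, so we can apply Lemma~\ref{lem:round}. If it returns a multicut, we stop. If it returns $F$, we multiply each $w_e$ by $1+F_e/(\kappa'c_e)$.

Suppose that no round returns a multicut. Let $F^*$ be the sum of the returned vectors, and let $\Gamma$ be the sum of $\ang{\ell,F}$ over the rounds. Each round multiplies $\|w\|_1$ by at most $1+\ang{\ell,F}/(\kappa'\tau)$. Since $1+x\ge2^x$ on $[0,1]$, at the end every arc satisfies
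\[2^{F^*_e/(\kappa'c_e)}\le w_e\le m\exp\big(\Gamma/(\kappa'\tau)\big).\]
Hence $F^*\le\frac2\tau(N'\tau+\Gamma)\,c$. On the other hand, $\opt(F^*)\ge\beta(\Gamma+N'\tau)$. It follows that $\OPT\ge\beta\tau/2$.

We try $\tau=2,4,8,\dots$ until a multicut is returned. This happens for some $\tau\le4\OPT/\beta$, after $m^{o(1)}$ calls to Lemma~\ref{lem:round}.
\end{proof}

\section{Finding a Split or a Witness}\label{sec:main}

In this section we prove Theorem~\ref{thm:sw}. Fix $Q$, and write $T$, $t$, $U$ for $T(Q)$, $t(Q)$, $U(Q)$. We identify a terminal with its location when speaking of paths and potentials.

Let $\eps$ be a power of two within a factor $2$ of $(\log\log m)^{-1/2}$, and set
\[
K=\lceil m^\eps\rceil,\qquad
\sigma=\begin{cases}1&\text{if }2k\le K,\\ \eps&\text{otherwise,}\end{cases}\qquad
\theta=\frac{\sigma}{8K},\qquad \beta_1=\frac1{40000}.
\]
Note that $K$ is $m^{o(1)}$ and exceeds every fixed power of $\log m$. If $2k>K$, then $\log\log k=\Omega(\log\log m)$. So in both cases
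\begin{equation}\label{eq:params}
\sigma^{-2}=O(\log\log k),\qquad \theta\log k\le\sigma,\qquad 1/K\le\gamma.
\end{equation}

\subsection{Covering the Distant Pairs}

An \emph{offer} is a triple $(L_j,R_j,r_j)$ with $L_j,R_j\subseteq T$ and a \emph{reward} $r_j\in\{\sigma,1\}$. It \emph{applies} to the ordered pairs in $L_j\times R_j$.

\begin{lemma}[Offers]\label{lem:offers}
Let $(x_a)_{a\in T}$ be points of norm at most $10$ in $\R^{O(\log m)}$. In $t\,m^{o(1)}$ time, we can construct at most $J=O(K^2\log^2m)$ offers and mark some terminals as \emph{covered}, so that the following hold with high probability.
\begin{enumerate}[label=(\alph*)]
\item If offer $j$ applies to $(a,b)$, then $\|x_a-x_b\|^2\ge\beta_1r_j$.
\item If $a$ and $b$ are covered and $\|x_a-x_b\|>1/2$, then an offer with reward $1$ applies to $(a,b)$.
\item If $a$ is not covered, then at most $t/K$ terminals $b$ have $\|x_a-x_b\|\le1/10$. For every other terminal $b$, some offer applies to $(a,b)$.
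\end{enumerate}
If $\sigma=1$, then all terminals are covered.
\end{lemma}

\begin{proof}
If $t\le K$, make every terminal a \emph{center}. This is the case whenever $\sigma=1$. Otherwise sample $\Theta(K\log m)$ centers uniformly from $T$. The \emph{cluster} of a center consists of the terminals within distance $1/10$ of it. A terminal is covered if it lies in a cluster. The first part of (c) holds with high probability.

For each ordered pair of centers at distance more than $3/10$, offer reward $1$ from the first cluster to the second. These clusters are at distance at least $1/10$, which gives (a) for these offers. Part (b) follows from the triangle inequality.

If $\sigma=\eps$, we add more offers. Let $h=\sqrt{\eps\ln m}/40$, and draw $\Theta(K\log m)$ standard Gaussian vectors $g$. For each $g$ and each integer $i$, offer reward $\sigma$ from
\[\{a:\ang{g,x_a}\le ih\}\qquad\text{to}\qquad\{b:\ang{g,x_b}\ge(i+1)h\},\]
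provided both sets are nonempty. With high probability, $|\ang{g,x_a-x_b}|\le5\sqrt{\ln m}\,\|x_a-x_b\|$ for all $g,a,b$. Hence each $g$ gives $O(\eps^{-1/2})$ offers. Moreover, any pair to which such an offer applies has
\[\|x_a-x_b\|^2\ge\frac{h^2}{25\ln m}=\beta_1\sigma.\]

Finally, let $\|x_a-x_b\|>1/10$. An offer of $g$ applies to $(a,b)$ whenever $\ang{g,x_b-x_a}\ge2h$. This event has probability at least
\[\Pr\big[\mathcal N(0,1)\ge\tfrac12\sqrt{\eps\ln m}\,\big]=\Omega\big(m^{-\eps/8}/\sqrt{\log m}\big),\]
which exceeds $1/K$. So with high probability it occurs for some $g$, simultaneously for all such pairs.
\end{proof}

\subsection{The Flow Step}

Given the offers, we build a network from a copy $G_0$ of $G[Q]$ and one further copy $G_j$ for each offer $j$. In each copy, the arc $e$ has cost $\ell_e$ and capacity $c_e$. For each offer $j$ we add the following arcs, all of capacity $U/t$:
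\begin{itemize}
\item for $a\in L_j$, an \emph{entry arc} of cost $0$ from $a$ in $G_0$ to $a$ in $G_j$;
\item for $b\in R_j$, an \emph{exit arc} of cost $-r_j$ from $b$ in $G_j$ to $b$ in $G_0$.
\end{itemize}
We compute a minimum-cost circulation. Its cost is $-p$, where $p\ge0$ is the \emph{profit}.

\begin{lemma}[Large Profit]\label{lem:large}
If $p\ge\theta U$, we obtain a circulation $F\le(J+1)c$ in $G[Q]$ and a weighted undirected graph $H$ on $T$ with the following properties. The edges of $H$ can be routed along directed paths, each in one of its two directions, with total flow at most $F$. Every weighted degree in $H$ is at most $2JU/t$. Finally,
\[\sum_{ab\in H}H_{ab}\|x_a-x_b\|^2\ge\beta_1\big(\ang{\ell,F}+\theta U\big).\]
\end{lemma}

\begin{proof}
Let $F$ be the sum of the flows in all copies. Entry and exit arcs join copies of the same vertex, so $F$ is a circulation. For $j\ge1$, decompose the flow in $G_j$ into cycles and paths from entry arcs to exit arcs. For each path from $a$ to $b$, add an edge $ab$ of the same weight to $H$. The degree bound follows from the capacities. The total reward collected is $\ang{\ell,F}+p$, so the inequality follows from Lemma~\ref{lem:offers}(a).
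\end{proof}

\begin{lemma}[Small Profit]\label{lem:small}
If $p<\theta U$, we obtain lengths $\ell'\ge\ell$ on $E(Q)$, a function $\pi:Q\to\R$, and a set of at most $t/K$ \emph{excused} terminals, such that
\begin{enumerate}[label=(\alph*)]
\item $\sum_{e\in E(Q)}c_e(\ell'_e-\ell_e)\le\theta U$;
\item $\pi(y)-\pi(x)\le\ell'_e$ for every arc $e=(x,y)\in E(Q)$;
\item if offer $j$ applies to $(a,b)$ and neither terminal is excused, then in $G[Q]$,
\[\dist_{\ell'}(a,b)\ge r_j-\sigma/4+\pi(b)-\pi(a).\]
\end{enumerate}
\end{lemma}

\begin{proof}
Take $\phi$ and $z$ as in \eqref{eq:dual}, and let $\pi$ be the restriction of $\phi$ to $G_0$. Let $\ell'_e$ be $\ell_e$ plus the sum of $z$ over the copies of $e$. Then (a) holds. In every copy, $\phi$ increases by at most $\ell'_e$ along $e$, which gives (b).

Let $\zeta(a)$ be the sum of $z$ over the entry and exit arcs of $a$. By \eqref{eq:dual}, $\sum_a\zeta(a)\le\theta t$. Excuse $a$ if $\zeta(a)>\sigma/8$. This excuses at most $8\theta t/\sigma=t/K$ terminals. For (c), follow the entry arc of $a$, a shortest path in $G_j$, and the exit arc of $b$. Adding up the increases of $\phi$ gives
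\[\pi(b)-\pi(a)\le\zeta(a)+\dist_{\ell'}(a,b)-r_j+\zeta(b).\qedhere\]
\end{proof}

\subsection{The Algorithm}

We run matrix MWU on $T$ with width $\omega=4J$ for
\[N=\Big\lceil\frac{1+16J\ln(2m)/\beta_1}{\theta}\Big\rceil\]
rounds. We set $\kappa=N(J+1)$ and $\beta=\beta_1/50$. Round $i$ proceeds as follows.

\begin{enumerate}
\item Compute the vectors $\hat v_a$ of Lemma~\ref{lem:sketch}. Let $O=\{a:\|\hat v_a\|>10\}$, so that $|O|\le t/100$.
\item\label{step:pen} \textbf{Penalty round.} If $\sum_{a\in O}\|\hat v_a\|^2\ge t/2$, set $A_i=\theta\,\Pi D_O\Pi$, where $D_O$ is the diagonal indicator matrix of $O$. Go to the next round.
\item\label{step:flow} Otherwise, let $x_a$ be the point nearest to $\hat v_a$ in the ball of radius $10$ around the origin. Construct the offers for these points and perform the flow step.
\item \textbf{Flow round.} If the profit is at least $\theta U$, take $F_i$ and $H_i$ from Lemma~\ref{lem:large}. Set $A_i$ to be $t/U$ times the Laplacian of $H_i$, and go to the next round.
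\item\label{step:split} If the profit is smaller, return the split constructed in Section~\ref{sec:split}.
\end{enumerate}
If all $N$ rounds are completed, return the sum $F$ of the circulations $F_i$.

The degree bound in Lemma~\ref{lem:large} gives $0\preceq A_i\preceq\omega\Pi$, as required. We also record that the points in Step~\ref{step:flow} are spread out.

\begin{lemma}[Spreading]\label{lem:spread}
In Step~\ref{step:flow}, for every $a\in T$, at most $(1-2\gamma)t$ terminals $b$ satisfy $\|x_a-x_b\|\le1/2$.
\end{lemma}

\begin{proof}
Since Step~\ref{step:pen} did not apply, $\frac1t\sum_b\|x_b\|^2\ge1/2$. The vectors $\hat v_b$ sum to zero. So the mean of the points $x_b$ has norm at most
\[\frac1t\sum_{b\in O}\|\hat v_b\|\le\sqrt{|O|/t}\le\frac1{10}.\]
Their variance is therefore at least $0.49$. If the claim failed for $a$, the variance would be at most $\frac1t\sum_b\|x_b-x_a\|^2\le\frac14+2\gamma\cdot20^2=0.45$.
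\end{proof}

\subsection{Extracting a Witness}

\begin{lemma}\label{lem:witness}
If all $N$ rounds are completed, then $F$ is a witness for $Q$.
\end{lemma}

\begin{proof}
Clearly $F\le\kappa c$. Let $X^*$ be any multicut, and order the strong components of $G-X^*$ topologically. Each component contains at most one terminal of each pair, and hence at most $t/2$ terminals of $T$. So there is a prefix $D\subseteq V$ of this order whose set $S$ of terminals has $\mu:=|S|/t\in[1/4,3/4]$. All arcs entering $D$ belong to $X^*$.

Let $h_S$ be the total weight of the edges between $S$ and $T\setminus S$ in all graphs $H_i$. Each such edge is routed across the boundary of $D$. Since $F$ is a circulation, half of its flow across this boundary enters $D$. Thus
\begin{equation}\label{eq:half}
F(X^*)\ge h_S/2.
\end{equation}

We apply Lemma~\ref{lem:regret} to the unit vector $f=(\mathbf 1_S-\mu\mathbf 1)/\sqrt{t\mu(1-\mu)}$, whose entries satisfy $f_a^2\le3/t$. In a penalty round, Lemma~\ref{lem:sketch} gives
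\[\ang{A_i,Y_i}=\frac\theta t\sum_{a\in O}\|v_a\|^2\ge\frac\theta4,\qquad\text{while}\qquad f^\top A_if\le0.03\,\theta.\]
Projection onto a ball does not increase distances. So in a flow round, Lemmas~\ref{lem:sketch} and~\ref{lem:large} give
\[\ang{A_i,Y_i}=\frac1U\sum_{ab\in H_i}(H_i)_{ab}\|v_a-v_b\|^2\ge\frac{\beta_1}2\Big(\frac{\ang{\ell,F_i}}U+\theta\Big).\]
The sum of $f^\top A_if$ over the flow rounds is $h_S/(U\mu(1-\mu))\le16h_S/(3U)$.

Substitute these bounds into Lemma~\ref{lem:regret}. Since $1/8-0.03\ge\beta_1/4$, we get
\[
\frac{16h_S}{3U}\ \ge\ \frac{\beta_1}4\Big(\frac{\ang{\ell,F}}U+\theta N\Big)-4J\ln t\ \ge\ \frac{\beta_1}4\Big(\frac{\ang{\ell,F}}U+1\Big),
\]
where the last step uses the choice of $N$. By \eqref{eq:half}, $F(X^*)\ge\frac{3\beta_1}{128}(\ang{\ell,F}+U)\ge\beta(\ang{\ell,F}+U)$.
\end{proof}

\subsection{Extracting a Split}\label{sec:split}

Suppose that the algorithm reaches Step~\ref{step:split}. Take $\ell'$, $\pi$ and the excused terminals from Lemma~\ref{lem:small}. In this subsection, distances in the graph refer to $\ell'$.

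\paragraph{Construction.}
\begin{enumerate}
\item \textbf{Cut into slabs.} Divide $\R$ into intervals of length $\sigma/4$. Their preimages under $\pi$ are the \emph{slabs}. Put in $X$ every arc of $E(Q)$ that goes from a slab to a higher slab. We choose the offset of the intervals that minimizes the cost of these arcs, which can be done by sorting. The \emph{current graph} is the disjoint union of the subgraphs induced by the slabs.
\item \textbf{Remove small balls.} While the current graph contains a terminal that is neither excused nor covered, grow a ball around it by Lemma~\ref{lem:grow}(a) with $R=\sigma/4$.
\item \textbf{Remove large balls.} While the current graph contains a terminal that is not excused, grow a ball around it by Lemma~\ref{lem:grow}(b) with $R=1/4$.
\end{enumerate}
We use Lemma~\ref{lem:grow} with the seed $s$ and $M=2U$, which is valid by Lemma~\ref{lem:small}(a). After growing a ball, we add to $X$ the arcs that leave it in the current graph, and we delete the ball. The parts are the balls $Q_1,Q_2,\dots$ and the set $Q_0$ of leftover vertices.

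\begin{lemma}\label{lem:count}
Every part contains at most $(1-\gamma)t$ terminals of $T$. Every small ball contains at most $2t/K$.
\end{lemma}

\begin{proof}
Let $a$ and $b$ be unexcused terminals in the same slab, and suppose that offer $j$ applies to $(a,b)$. By Lemma~\ref{lem:small}(c),
\begin{equation}\label{eq:far}
\dist(a,b)\ge r_j-\sigma/2\ge r_j/2.
\end{equation}
Distances in the current graph are no smaller.

Consider a small ball around $a$. By \eqref{eq:far}, no offer applies to $(a,b)$ for an unexcused terminal $b$ in the ball. By Lemma~\ref{lem:offers}(c), there are at most $t/K$ such terminals. At most $t/K$ terminals are excused.

Consider a large ball around $a$. All unexcused terminals still present are covered. By \eqref{eq:far} and Lemma~\ref{lem:offers}(b), each unexcused terminal $b$ in the ball has $\|x_a-x_b\|\le1/2$. By Lemma~\ref{lem:spread}, the ball contains at most $(1-2\gamma)t+t/K\le(1-\gamma)t$ terminals.

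Finally, $Q_0$ contains only excused terminals.
\end{proof}

\begin{lemma}\label{lem:split}
The construction returns a split of $Q$, for a suitable absolute constant $C_0$.
\end{lemma}

\begin{proof}
No arc of $G[Q]-X$ goes to a higher slab, so each strong component lies in one slab. If it meets a ball, then it is contained in the first ball that it meets. This proves (S1), and Lemma~\ref{lem:count} proves (S2). It remains to prove (S3).

\paragraph{Drop in Potential.}
Let $U_i$ be $s$ times the number of terminals of $T$ in $Q_i$, plus the $\ell$-volume of the arcs of $E(Q)$ with tail in $Q_i$. Then $\sum_iU_i=U$ and $U(Q_i)\le U_i$. Let $t_i$ be the number of terminals of $T$ in $Q_i$, or $1$ if there are none. Each ball contains a terminal, so $U_i\ge s$ for $i\ge1$. Define
\[d_0=\ln\frac t{t_0},\qquad d_i=\ln\frac U{U_i}+\ln\frac t{t_i}\quad(i\ge1).\]
Then $\Phi(Q_i)\le U_i(\ln(Ut/s)-d_i)$ for every $i$. Therefore
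\[\Phi(Q)-\sum_i\Phi(Q_i)\ \ge\ \Delta:=\sum_iU_id_i.\]
By Lemma~\ref{lem:count} and $t\ge2$, every $d_i$ is at least $\gamma$. In particular, $\Delta\ge\gamma U$.

\paragraph{Cost of the Cut.}
By Lemma~\ref{lem:small}(b), a random offset cuts the arc $e$ with probability at most $4\ell'_e/\sigma$. So the slabs cost at most $8U/\sigma=O(\Delta/\sigma)$.

Let $Z_i$ be the sum of $c_e(\ell'_e-\ell_e)$ over the arcs of $E(Q)$ with tail in $Q_i$. By Lemma~\ref{lem:small}(a) and \eqref{eq:params},
\begin{equation}\label{eq:Z}
\sum_iZ_i\le\theta U\le\sigma U/\log k.
\end{equation}
When the ball $Q_i$ is grown, we have $b(Q_i)\le U_i+Z_i\le M$. Also $M/s\le14k$.

Small balls occur only if $\sigma=\eps$. For a small ball, Lemma~\ref{lem:count} gives $d_i\ge\ln(K/2)=\Omega(\sigma\log k)$. So its cost is at most
\[O\Big(\frac{\log k}\sigma\Big)(U_i+Z_i)\ \le\ O(\sigma^{-2})\,U_id_i+O\Big(\frac{\log k}\sigma\Big)Z_i.\]
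For a large ball, we use that $b\ln(eM/b)$ is increasing on $(0,M]$ and that $d_i\ge\gamma$. Its cost is at most
\[O(\log\log k)\,(U_i+Z_i)\ln\frac{2eU}{U_i}\ \le\ O(\log\log k)\,(U_id_i+Z_i\log k).\]
Summing these bounds and using \eqref{eq:params} and \eqref{eq:Z}, we obtain
\[c(X)=O(\sigma^{-2}+\log\log k)\,\Delta=O(\log\log k)\,\Delta.\qedhere\]
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:sw}]
Correctness follows from Lemmas~\ref{lem:witness} and~\ref{lem:split}. For the running time, let $q=|Q|+|E(Q)|+t$. The parameters $J$, $N$ and $\kappa$ are all $m^{O(\eps)}=m^{o(1)}$. Each round solves one minimum-cost circulation problem of size $O(Jq)$, whose data become polynomially bounded integers after scaling. Each graph $H_i$ has $O(Jq)$ edges, so a sketch takes $q\,m^{o(1)}$ time. Region growing takes $q\log^{O(1)}m$ time in total, since the arcs scanned for a ball are deleted with it.
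\end{proof}

\section{Approximating Feedback Sets}\label{sec:feedback}

By Lemma~\ref{lem:outer}, Theorem~\ref{thm:multicut} holds for Symmetric Multicut. The remaining claims follow from standard reductions.

\begin{proof}[Proof of Theorems~\ref{thm:main} and~\ref{thm:multicut}]
For subset \FAS, subdivide each special arc $e=(u,v)$ by a new vertex $x_e$. Give both halves cost $c_e$, and add the pair $\{u,x_e\}$. This pair is strongly connected exactly when both halves survive and lie on a cycle. So solutions of the two problems can be converted into each other without increasing the cost.

For subset \FVS, replace each vertex $v$ by an arc $(v^-,v^+)$ and each arc $(u,v)$ by an arc $(u^+,v^-)$. Give both kinds of arcs the cost $c_v$. Add the pair $\{v^-,v^+\}$ for each special vertex $v$. This pair is strongly connected exactly when $(v^-,v^+)$ lies on a cycle. Every cycle through $(u^+,v^-)$ also uses $(v^-,v^+)$. So a multicut can be converted, at no extra cost, into one that uses only arcs $(v^-,v^+)$. Such multicuts are exactly the subset feedback vertex sets.

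For Theorem~\ref{thm:main}, make all arcs or all vertices special. After merging parallel arcs and adding their costs, $k\le n^2$, so the ratio is $O(\log n\log\log n)$.
\end{proof}

\appendix
\section{Missing Proofs from Section~\ref{sec:prelim}}\label{sec:missing}

\begin{proof}[Proof of Lemma~\ref{lem:grow}]
Let $B_r$ be the ball of radius $r$, and define
\[g(r)=s+\sum_{e=(x,y)}c_e\min\{\ell'_e,\ \max\{0,\,r-\dist(v,x)\}\}.\]
This function is continuous and piecewise linear. It satisfies $s\le g(r)\le b(B_r)\le M$, and its right derivative is at least $c(\delta^+(B_r))$. The right sides of (a) and (b) are nondecreasing in $b(B)\in(0,M]$.

If (a) failed for all $r\in[0,R]$, then $\ln g$ would increase by more than $\ln(M/s)$ on this interval. If (b) failed for all $r\in[0,R]$, then $\ln\ln(eM/g)$ would decrease by more than $\ln\ln(eM/s)$. Both conclusions contradict $s\le g\le M$.

To find the ball, run Dijkstra's algorithm from $v$ while maintaining $b(B)$ and $c(\delta^+(B))$. Test the inequality whenever all vertices at a given distance have been settled.
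\end{proof}

\begin{proof}[Proof of Lemma~\ref{lem:regret}]
Work in the image of $\Pi$, and let $\Psi_i=\tr\exp(-\sum_{j\le i}A_j/\omega)$. Then $\Psi_0\le t$. The Golden--Thompson inequality and the bound $e^{-x}\le1-x/2$ on $[0,1]$ give
\[\Psi_i\le\Psi_{i-1}\big(1-\ang{A_i,Y_i}/(2\omega)\big).\]
On the other hand, $\Psi_N\ge\exp(-\sum_if^\top A_if/\omega)$. Taking logarithms proves the lemma.
\end{proof}

\begin{proof}[Proof of Lemma~\ref{lem:sketch}]
The matrix $B=\sum_{j<i}A_j/\omega$ has its spectrum in $[0,N]$ and commutes with $\Pi$. A Taylor polynomial $q$ of degree $O(N)$ approximates $e^{-x/2}$ on this interval with relative error at most $0.01$. Hence $\Pi q(B)^2$ is within a factor $1\pm0.03$ of $\Pi\exp(-B)$ in the semidefinite order.

Let $\Xi$ be a standard Gaussian matrix with $t$ rows and $\Theta(\log m)$ columns. Let the vectors $\hat v_a$ be the rows of $\Pi q(B)\Xi$, scaled so that $\sum_a\|\hat v_a\|^2=t$. They sum to zero. By the Johnson--Lindenstrauss lemma \cite{JL84}, with high probability, multiplication by $\Xi$ preserves all squared norms and squared pairwise distances of the rows within $1\pm0.1$, up to a common factor. Since also $\sum_a\|v_a\|^2=t$, each of these quantities exceeds its value for the vectors $v_a$ by a factor of at most $\frac{1.03\cdot1.1}{0.97\cdot0.9}<2$.
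\end{proof}

\end{document}
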